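\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\SX}{\mathfrak{X}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\de}{\partial}
\newcommand{\til}{\widetilde}
\newcommand{\Nh}{N^{\mathrm{hol}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Id}{Id}

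\begin{document}

\title{Lie's theorems for singular foliations via paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental groupoid of a singular foliation has finite dimensional charts and differentiates back to the foliation. The same holds for a class of sheaves of Lie--Rinehart algebras which contains all Lie algebroids and all singular subalgebroids. This class is exactly what one obtains by differentiating diffeological groupoids with such charts, and Lie's three theorems hold for it. The holonomy groupoid turns out to be the smallest integration of a foliation, and the comparison theorem of Garmendia and Villatoro is recovered as a special case. Finally, we prove that the charts cannot be replaced by Lie groupoids: there is a singular foliation of $\RR^3$, with three generators, which is not the image of a Lie algebroid on any neighborhood of the origin. This answers a question of Androulidakis and Zambon.
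\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
A regular foliation is integrated by the groupoid of leafwise paths up to homotopy. Every other source connected integration is a quotient of this fundamental groupoid, and the smallest one is the holonomy groupoid. Each of them gives back the foliation when it is differentiated.

A singular foliation is a locally finitely generated, involutive sheaf of modules of vector fields. Androulidakis and Skandalis~\cite{AS} built its holonomy groupoid out of finite dimensional manifolds called bisubmersions. Garmendia and Villatoro~\cite{GV} built a fundamental groupoid and a holonomy groupoid as diffeological quotients of a space of paths, in the manner of Crainic and Fernandes~\cite{CF}. Their main result~\cite[Theorem 5.2.1]{GV} is that the two holonomy groupoids are isomorphic. Thus the holonomy quotient of the path space has a finite dimensional presentation. The fundamental groupoid is described in~\cite{GV} one leaf at a time.

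These constructions have since been extended in two ways. The first uses an ambient groupoid. Zambon~\cite{Zam} defined the holonomy groupoid of a singular subalgebroid relative to a Lie groupoid, Androulidakis and Zambon~\cite{AZ3} differentiated it by means of its map to that Lie groupoid, and Tribouillard and Zambon~\cite{TZ} extended the construction to local Lie groupoids. The second is intrinsic. Villatoro~\cite{V1} attached a set theoretic groupoid of paths to any sheaf of Lie--Rinehart algebras. Both~\cite{V1} and~\cite{AZ3} point out that no way was known to recover the sheaf from its groupoid of paths. For Lie algebroids, Villatoro~\cite{V2} found one, using quasi-\'etale diffeological groupoids, and left Lie's second theorem for later. Differentiation in tangent categories is developed in~\cite{AB}, and the holonomy of Lie algebroids in~\cite{JV}.

The goal of this paper is to extend the theorem of Garmendia and Villatoro to a full Lie correspondence, and then to decide whether this correspondence can be reduced locally to the one for Lie groupoids.

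\subsection*{Charts for the fundamental groupoid}
We call a sheaf $\CA$ of Lie--Rinehart algebras \emph{tame} if it is locally finitely generated, its sections are determined by their values, and its fibers have constant dimension along each leaf. In Section~\ref{sec:paths} we prove that products of exponentials define a surjective local subduction from a disjoint union of manifolds onto $\Pi_1(\CA)$ (Theorem~\ref{thm:charts}). So the finite dimensional presentation exists before any holonomy quotient is taken, and it needs neither an injective anchor nor an ambient algebroid.

\subsection*{Lie's theorems}
We call a diffeological groupoid over a manifold \emph{charted} if each unit is reached by a local subduction from a manifold in which its preimage is totally disconnected. In Section~\ref{sec:diff} we differentiate such groupoids. Our main result, Theorem~\ref{thm:main}, says that the sheaves obtained in this way are exactly the tame ones, and that $\Lie$ and $\Pi_1$ are inverse equivalences between source simply connected charted groupoids and tame sheaves. This solves the recovery problem above. The groupoids of~\cite{V2} are charted, so we also obtain a version of Lie's second theorem for them.

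\subsection*{The holonomy groupoid}
In Section~\ref{sec:hol} we classify the source connected integrations of a tame sheaf. For a singular foliation there is a smallest one, and it is isomorphic to both holonomy groupoids (Theorem~\ref{thm:hol}). This contains the main theorem of~\cite{GV}.

\subsection*{Comparison to Lie algebroids}
One would like the charts to be Lie groupoids. This would require every singular foliation to be, locally, the image of the anchor of a Lie algebroid. Whether that is so was asked by Androulidakis and Zambon~\cite{AZ1}, who gave a global counterexample with fibers of unbounded dimension; see also~\cite{LLR}. Laurent-Gengoux, Lavau and Strobl~\cite{LLS} found an obstruction to algebroids of minimal rank, and Davis, Hung, Ko and Qi~\cite{DHKQ} recently gave a positive answer for vector fields vanishing to a prescribed order at a point. In Section~\ref{sec:counter} we show that the answer is no, whatever the rank (Theorem~\ref{thm:counter}). That section can be read on its own. The example uses flat functions, and we do not settle the question for real analytic foliations.

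\section{Lie--Rinehart structures}
Base manifolds are Hausdorff and second countable. Repeated indices are summed.

\subsection{Tame structures}
A \emph{Lie--Rinehart structure} on $M$ is a sheaf $\CA$ of $C^\infty_M$-modules with a Lie bracket and a $C^\infty_M$-linear, bracket preserving anchor $\rho\colon\CA\to\SX_M$, such that $[e,fe']=f[e,e']+\rho(e)(f)e'$. Its \emph{fiber} at $x$ is $A_x:=\CA(M)/I_x\CA(M)$, where $I_x$ is the ideal of functions vanishing at $x$. The class of a section $e$ in $A_x$ is its \emph{value} $e(x)$.

Suppose $\CA$ is locally finitely generated. By Nakayama's lemma, sections whose values span $A_x$ generate $\CA$ near $x$. Moreover $\rho(\CA)$ is a singular foliation, so $M$ is partitioned into leaves, which are initial submanifolds~\cite{Her,AS}.

\begin{defi}[Tame]
A Lie--Rinehart structure is \emph{tame} if:
\begin{enumerate}[(T1)]
\item it is locally finitely generated;
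\item a local section all of whose values vanish is zero;
\item $\dim A_x$ is constant along each leaf.
\end{enumerate}
\end{defi}
Condition (T2) is called being fiber determined in~\cite{V1}.

\begin{ex}
Let $\CA$ be a locally finitely generated involutive submodule of the sections of a Lie algebroid $E$, for instance a singular foliation. Then (T2) is clear. Let $e_i$ be local generators, let $e$ be a section, and write $[e,e_i]=c_i^je_j$. The matrix $c$ and the vector field $\rho(e)$ define a derivation of a trivial bundle, which the $e_i$ intertwine with $[e,\cdot]$. Hence the flow of $[e,\cdot]$ on $E$ preserves $\CA$, as in~\cite[Proposition 1.6]{AS}. This gives (T3), so $\CA$ is tame.
\end{ex}

\begin{ex}
Conditions (T2) and (T3) are independent, even given (T1). On $\RR$, the module $C^\infty_\RR/(x^2)$ with zero bracket and anchor fails only (T2). Let $J$ be the ideal of functions vanishing on $(-\infty,0]$. It is stable under differentiation, and $\SX_\RR\ltimes(C^\infty_\RR/J)$ fails only (T3).
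\end{ex}

\subsection{The fiberspace}
Let $\CA$ be tame and put $A:=\bigsqcup_xA_x$. As in~\cite{GV}, a map $a$ into $A$ is \emph{smooth} if its base map $\gamma$ is smooth and locally $a=a^ie_i(\gamma)$, with smooth coefficients $a^i$ and local sections $e_i$. Any set of local generators can be used for this. For such generators we write $[e_i,e_j]=c_{ij}^ke_k$.

The restriction $A_L$ of $A$ to a leaf $L$ is a transitive Lie algebroid. Indeed, by (T3), sections whose values form a basis of $A_x$ are a frame along $L$ near $x$. A section vanishing along $L$ has coefficients vanishing along $L$, so the bracket restricts by the Leibniz rule.

\begin{defi}[Morphism]
A \emph{morphism} of tame structures $\CA\to\CA'$ covering $f\colon M\to M'$ is a smooth, fiberwise linear map $F\colon A\to A'$ over $f$ such that $\rho\circ F=df\circ\rho$ and each restriction $A_L\to A'_{L'}$ is a Lie algebroid morphism. Here $L'$ is the leaf containing $f(L)$.
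\end{defi}
By (T2), morphisms covering the identity are just the maps of sheaves of modules which preserve anchors and brackets. The morphisms of foliated manifolds of~\cite[\S6.3]{GV} induce morphisms in our sense.

\section{Diffeology}
\subsection{Basics}
We refer to~\cite{IZ} for diffeology. A map defined on a product involving closed intervals is smooth if it is locally the restriction of a plot. A subset of a diffeological space is \emph{totally disconnected} if every smooth curve in it is constant.

A smooth map $\eta\colon W\to X$ is a \emph{local subduction} if, whenever $p$ is a plot of $X$ and $p(v_0)=\eta(w)$, there is a smooth lift $\ell$ of $p$ near $v_0$ with $\ell(v_0)=w$. We do not require $\eta$ to be onto. We call $\eta$ \emph{\'etale} if in addition the germ of $\ell$ is always unique (compare~\cite{Ahm}). Note that if $\eta=\eta'\circ\pi$ is a local subduction, with $\eta'$ smooth and $\pi$ smooth and onto, then $\eta'$ is a local subduction.

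\begin{lem}\label{lem:etale}
Let $W,W'$ be manifolds, let $\eta\colon W\to X$ be \'etale, and let $\eta'\colon W'\to X$ be a local subduction with $\eta'(w')=\eta(w)$. Let $h\colon(W',w')\to(W,w)$ be the germ with $\eta h=\eta'$. If $\eta'$ is \'etale, or if $\eta'^{-1}(\eta(w))$ is totally disconnected, then $h$ is a germ of diffeomorphism. In particular $\eta'$ is \'etale near $w'$.
\end{lem}
\begin{proof}
Lift $\eta$ to $g\colon(W,w)\to(W',w')$. By uniqueness $hg=\Id$, so $h$ is a submersion at $w'$. In the first case $gh=\Id$ as well. In the second, the submanifold $h^{-1}(w)$ has dimension zero.
\end{proof}

\subsection{Charted groupoids}
Let $G\rightrightarrows M$ be a diffeological groupoid over a manifold. We write $\bs,\bt$ for its source and target, $G_x:=\bs^{-1}(x)$, and $R_g$ for right translation.

\begin{defi}[Chart]
A \emph{chart at $x\in M$} is a local subduction $\chi\colon U\to G$ from a manifold such that $\chi^{-1}(1_x)$ is nonempty and totally disconnected. The groupoid is \emph{charted} if it has a chart at every point of $M$.
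\end{defi}

Lie groupoids are charted. So are the groupoids of~\cite{V2}, whose charts are required to have all fibers totally disconnected and to satisfy a rigidity axiom.

The unit map lifts to a local section of $\bs\chi$ through a given point of $\chi^{-1}(1_x)$. So we may, and always will, assume that $U$ is a neighborhood of $(0,x)$ in $\RR^n\times M$ with
\[ \bs\chi(\lambda,y)=y,\qquad \chi(0,y)=1_y. \]
Each restriction $\chi_y\colon U_y\to G_y$ is a local subduction.

\subsection{Unique lifting}
The next two results show that no rigidity axiom is needed.

\begin{lem}\label{lem:group}
If a diffeological group $H$ admits a local subduction from a nonempty manifold, then it admits an \'etale map from a nonempty manifold.
\end{lem}
\begin{proof}
Let $k$ be the least dimension of a nonempty manifold with a local subduction to $H$, and call local subductions of this dimension minimal. Translates and open restrictions of minimal maps are minimal. If $\eta,\eta'$ are minimal and $\eta=\eta'f$, then $df$ is invertible on a dense set. Otherwise $f$ would have constant rank $r<k$ on some open set, and there $\eta$ would descend to a local subduction of dimension $r$.

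Take a minimal $\eta\colon Y\to H$ whose image contains $1$. Lift the multiplication to $m\colon Y_1\times Y_2\to Y$, where $Y_1,Y_2\subseteq Y$ are open and $\eta m(y_1,y_2)=\eta(y_1)\eta(y_2)$. By the first paragraph each of the partial derivatives $\de_1m$, $\de_2m$ is invertible on a dense open set. Shrink $Y_1,Y_2$ so that both are invertible everywhere.

The fibers of $\eta|_{Y_2}$ are totally disconnected. If not, one of them contains a curve $c$ with $\dot c(0)\neq0$. Choose a hypersurface $S\subseteq Y_1$ such that $(y,t)\mapsto m(y,c(t))$ is a local diffeomorphism from $S\times\RR$ to $Y$ at some point $(y_1,0)$. Its composite with $\eta$ is a local subduction near that point. The composite does not depend on $t$, so it descends to an open subset of $S$. This contradicts the choice of $k$.

Now let $\ell,\ell'$ be lifts to $Y_1$ of the same plot, with $\ell(v_0)=\ell'(v_0)$. Fix $y_2\in Y_2$. The implicit function theorem gives a smooth $c$ near $v_0$ with $c(v_0)=y_2$ and
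\[ m(\ell(v),c(v))=m(\ell'(v),y_2). \]
Applying $\eta$ shows that $\eta c$ is constant, so $c=y_2$ near $v_0$. Since $m(\cdot,y_2)$ is locally injective, $\ell=\ell'$ near $v_0$. Thus $\eta|_{Y_1}$ is \'etale.
\end{proof}

\begin{prop}\label{prop:rigid}
If $\chi$ is a chart at $x$, then $\chi_x\colon U_x\to G_x$ is \'etale near $0$.
\end{prop}
\begin{proof}
Put $\tau:=\bt\chi_x$. For small $\lambda$, the map $\varphi(y):=\bt\chi(\lambda,y)$ is a local diffeomorphism at $x$. Hence $g\mapsto\chi(\lambda,\bt g)\,g$ is a diffeomorphism between open subsets of $G_x$, taking $1_x$ to $\chi_x(\lambda)$. Its composite with $\chi_x$ at $0$, and $\chi_x$ at $\lambda$, are germs of local subductions through the same point, so they factor through each other. Therefore the rank of $\varphi\tau$ at $0$ equals the rank of $\tau$ at $\lambda$. So $\tau$ has constant rank near $0$. After shrinking, it is a submersion onto a submanifold $S\subseteq M$, with a section $\sigma$ such that $\sigma(x)=0$.

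The restriction of $\chi_x$ to $\tau^{-1}(x)$ is a local subduction to the isotropy group $H$ at $x$. Lemma~\ref{lem:group} and a translation give an \'etale map $\eta\colon Y\to H$ whose image contains $1_x$. We claim that
\[ S\times Y\to G_x,\qquad (z,y)\mapsto\chi_x(\sigma(z))\,\eta(y) \]
is \'etale. Let $p$ be a plot through the image of $(z,y)$. Then $p\,\eta(y)^{-1}$ lifts locally to $U_x$, so $\bt p$ is locally a smooth map into $S$. The first component of a lift of $p$ must be $\bt p$. The second must be a lift of $\chi_x(\sigma(\bt p))^{-1}p$ through $y$, and this exists and is unique. The claim follows, and Lemma~\ref{lem:etale} finishes the proof.
\end{proof}

From now on we shrink each chart at $x$ so that $\chi_x$ is \'etale.

\section{\texorpdfstring{$A$}{A}-paths}\label{sec:paths}
Throughout this section $\CA$ is tame and $I=[0,1]$.

\subsection{Homotopy}
An \emph{$A$-path} is a smooth map $a\colon I\to A$ whose base path satisfies $\dot\gamma=\rho(a)$. It stays over one leaf. It can be prolonged slightly beyond $I$ by extending its coefficients and solving for $\gamma$. A \emph{square} is a pair $a(t,s),b(t,s)$ of smooth maps into $A$ over the same map $\gamma$, such that $\rho(a)=\de_t\gamma$, $\rho(b)=\de_s\gamma$ and
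\begin{equation}\label{eqn:square}
\bigl(\de_tb^k-\de_sa^k+c_{ij}^k(\gamma)\,a^ib^j\bigr)\,e_k(\gamma)=0.
\end{equation}
This says that $a\,dt+b\,ds$ is a Lie algebroid morphism into some $A_L$, so it does not depend on the choice of generators or coefficients. A \emph{homotopy} from $a(\cdot,0)$ to $a(\cdot,1)$ is a square on $I^2$ with $b(0,s)=b(1,s)=0$.

\begin{defi}[Fundamental groupoid]
$\Pi_1(\CA)$ is the set of homotopy classes of $A$-paths. Its plots are the maps which are locally of the form $v\mapsto[a(v,\cdot)]$, with $a(v,t)$ smooth.
\end{defi}

As a set, $\Pi_1(\CA)$ is the union of the groupoids $\CG(A_L)$ of~\cite{CF}. We use the following facts from~\cite[\S\S1--3]{CF}.
\begin{enumerate}[(CF1)]
\item Homotopy classes are invariant under reparameterization and form a groupoid under concatenation. The construction is functorial for Lie algebroid morphisms.
\item Let $\mathfrak g_x:=\ker(\rho|_{A_x})$. Then $\CG(\mathfrak g_x)$ is the simply connected Lie group of $\mathfrak g_x$, the class of a path being the endpoint of the curve from $1$ with that right logarithmic derivative. The kernel of $\CG(\mathfrak g_x)\to\CG(A_L)$ is a homomorphic image of $\pi_2(L,x)$ \cite[Proposition 3.5]{CF}. In particular it is countable.
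\end{enumerate}
Concatenation can be done with a fixed reparameterization which is constant near the endpoints, so $\Pi_1(\CA)$ is a diffeological groupoid. For a singular foliation it is the fundamental groupoid of~\cite{GV}, by Claims 1 and 2 in the proof of~\cite[Theorem 4.2.1]{GV}. We write $[a]_{t_0}^{t_1}$ for the class of the restriction of $a$ to $[t_0,t_1]$.

\begin{lem}\label{lem:complement}
Let $a(v,t,s)$ be a smooth family of $A$-paths in $t$, whose initial point does not depend on $s$. There is a unique $b(v,t,s)$ with $b(v,0,s)=0$ such that $(a,b)$ is a square for every $v$. It is smooth in all variables. For fixed $v$,
\begin{equation}\label{eqn:slide}
[a(\cdot,s_1)]_0^t=[b(t,\cdot)]_{s_0}^{s_1}\;[a(\cdot,s_0)]_0^t .
\end{equation}
\end{lem}
\begin{proof}
In a frame of $A_L$, equation~\eqref{eqn:square} is a linear ordinary differential equation for $b$. This gives uniqueness, so existence may be proved locally in $(v,s)$. Using cutoff functions, choose finitely many sections $e_i$ which generate $\CA$ near the compact image of one base path. Using a partition of unity in $t$, write $a=a^ie_i(\gamma)$. Solve
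\begin{equation}\label{eqn:complement}
\de_tb^k=\de_sa^k-c_{ij}^k(\gamma)\,a^ib^j,\qquad b^k|_{t=0}=0,
\end{equation}
and put $b:=b^ke_k(\gamma)$. Let $X_i:=\rho(e_i)$, and let $X_i'$ be its Jacobian matrix in local coordinates. Since $c_{ij}^kX_k=X_j'X_i-X_i'X_j$, we find
\[ \de_t(b^jX_j)=(\de_sa^k)X_k+a^iX_i'\,(b^jX_j),\qquad \de_t\de_s\gamma=(\de_sa^k)X_k+a^iX_i'\,\de_s\gamma. \]
Both $b^jX_j$ and $\de_s\gamma$ vanish at $t=0$, so they are equal, and $(a,b)$ is a square. Equation~\eqref{eqn:slide} follows from (CF1), because the two ways around a rectangle are homotopic.
\end{proof}
We call $b$ the \emph{complement} of $a$.

\subsection{Exponential charts}
Let $e_1,\dots,e_n$ generate $\CA$ on a neighborhood $O$ of $x$. For $(\lambda,y)$ in a neighborhood $U$ of $(0,x)$ in $\RR^n\times O$, let $\gamma_{\lambda,y}\colon I\to O$ be the integral curve of $\lambda^i\rho(e_i)$ starting at $y$. Put
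\[ a_{\lambda,y}:=\lambda^ie_i(\gamma_{\lambda,y}),\qquad \exp(\lambda,y):=[a_{\lambda,y}]. \]
Consider a curve $u(s)=(\lambda(s),y)$ in $U_y$. Equation~\eqref{eqn:complement} is linear in $\dot\lambda$, so the complement of the family $a_{u(s)}$ has coefficients
\[ b^k(1,s)=\theta^k_j(u(s))\,\dot\lambda^j(s) \]
for a smooth matrix function $\theta$ on $U$. Moreover $\theta(0,y)=\Id$. We always take $U$ so small that $\theta$ is invertible. For Lie algebroids this is the Maurer--Cartan form of~\cite{CF,CMS}.

Define vector fields $\til e_k:=(\theta^{-1})_k^j\,\de/\de\lambda^j$ on $U$. Suppose that $a=a^i(t)e_i(\gamma(t))$ is an $A$-path, and that $u$ is an integral curve of $a^i(t)\til e_i$ with $\bt\exp u(0)=\gamma(0)$. Then $b(1,\cdot)=a^ie_i(\bt\exp u)$ is an $A$-path, so $\bt\exp u$ solves the same equation as $\gamma$. Hence $b(1,\cdot)=a$, and~\eqref{eqn:slide} gives
\begin{equation}\label{eqn:lift}
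\exp u(t)=[a]_0^t\,\exp u(0).
\end{equation}

Choose such a set $U$ around $(0,x)$ for each $x\in M$. Let $\CW$ be the disjoint union of all the manifolds $U_m\times_M\dots\times_MU_1$ of composable words in these sets.

\begin{thm}\label{thm:charts}
Let $\CA$ be tame.
\begin{enumerate}[(a)]
\item The map $\exp\colon U\to\Pi_1(\CA)$ is a local subduction.
\item If the $e_i(x)$ form a basis of $A_x$, then $\exp$ is a chart at $x$.
\item The map $\CW\to\Pi_1(\CA)$, $(u_m,\dots,u_1)\mapsto\exp u_m\cdots\exp u_1$, is a surjective local subduction.
\end{enumerate}
\end{thm}

The key step is to spread a homotopy from one path to its neighbors, which may lie over other leaves.

\begin{lem}\label{lem:normalize}
Let $q$ be a plot of $\Pi_1(\CA)$ with $q(v_0)=1_z$, and let $e_1,\dots,e_n$ generate $\CA$ near $z$. Near $v_0$, the plot $q$ is represented by a smooth family of $A$-paths $a^i(v,t)e_i(\gamma(v,t))$ with $a^i(v_0,t)=0$.
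\end{lem}
\begin{proof}
Write $q(v)=[p(v,\cdot)]$. There is a homotopy, with paths $h(\cdot,s)$ over a leaf $L$, from the zero path at $z$ to $p(v_0,\cdot)$. Choose sections $f_1,\dots,f_N$ generating $\CA$ near the image of its base map, and write $p$ near $v_0$ with coefficients $p^j(v,t)$. The $f_j$ define a surjection from a trivial bundle over $I^2$ onto the pullback of $A_L$. So $h$ has smooth coefficients $h^j(t,s)$, and we may prescribe $h^j(t,1)=p^j(v_0,t)$. Put
\[ k^j(v,t,s):=h^j(t,s)+p^j(v,t)-p^j(v_0,t). \]
Let $k(v,\cdot,s)$ be the $A$-path with these coefficients which starts at $\bs q(v)$. For $v=v_0$ it is $h(\cdot,s)$, so it exists for all $v$ near $v_0$ and all $s\in I$. For $s=1$ it is $p(v,\cdot)$. If $b$ is the complement of $k$, then~\eqref{eqn:slide} gives
\[ q(v)=[b(v,1,\cdot)]\;[k(v,\cdot,0)]. \]
Both paths on the right are zero when $v=v_0$. Concatenating them, we represent $q$ by a smooth family $a(v,t)$ with $a(v_0,t)=0\in A_z$.

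Write $a=a^ie_i(\gamma)$ near $v_0$. The vector $(a^i(v_0,t))_i$ lies in the kernel $K$ of $\RR^n\to A_z$. If $\kappa\in K$, then $\kappa^ie_i=\phi^ie_i$ near $z$ for functions $\phi^i$ vanishing at $z$. So $\kappa$ is the value at $z$ of a relation among the $e_i$. Choose relations $r_\mu$ whose values form a basis of $K$, and write $a^i(v_0,t)=\kappa^\mu(t)r_\mu^i(z)$. Subtracting $\kappa^\mu(t)r^i_\mu(\gamma(v,t))$ from $a^i(v,t)$ leaves $a$ unchanged and gives the required coefficients.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:charts}]
(a) Let $p$ be a plot with $p(v_0)=\exp u_0$, where $u_0=(\lambda_0,y_0)$. Apply Lemma~\ref{lem:normalize} to
\[ q(v):=p(v)\,\exp(\lambda_0,\bs p(v))^{-1}. \]
Let $u(v,t)$ be the integral curve of $a^i(v,t)\til e_i$ starting at $(\lambda_0,\bs p(v))$. For $v=v_0$ it is constant, so it exists on $I$ for $v$ near $v_0$. By~\eqref{eqn:lift}, $u(v,1)$ is a lift of $p$ through $u_0$.

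(b) Let $u(s)$ be a curve in $\exp^{-1}(1_x)$. The path $\xi:=\theta^k_j(u)\dot\lambda^je_k(x)$ lies in $\mathfrak g_x$. By~\eqref{eqn:slide}, $[\xi]_{s_0}^s=1_x$ for all $s$. By (CF2), the curve in $\CG(\mathfrak g_x)$ with logarithmic derivative $\xi$ stays in a countable set, so $\xi=0$. Since $\theta$ is invertible and the $e_k(x)$ are independent, $u$ is constant.

(c) Any $A$-path can be cut into finitely many pieces, each so short that~\eqref{eqn:lift} applies to it with $u$ starting on the zero section. So the map is onto. Let $p$ be a plot through the image of $(u_m,\dots,u_1)$. Keep the $\lambda$-components of $u_1,\dots,u_{m-1}$ fixed and let their base points vary with $\bs p$. Dividing $p$ on the right by the resulting product gives a plot through $\exp u_m$, which lifts by (a).
\end{proof}

Keeping all the $\lambda$-components of a word fixed shows that every arrow of $\Pi_1(\CA)$ lies on a \emph{local bisection}, that is, a smooth local section $\sigma$ of $\bs$ for which $\bt\sigma$ is a diffeomorphism between open sets.

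\section{Differentiation}\label{sec:diff}
Throughout this section $G\rightrightarrows M$ is charted.

\subsection{The Lie--Rinehart structure of a groupoid}
Every $g\in G_x$ is in the image of an \'etale map from a manifold, namely $R_g\circ\chi_z$ for a chart $\chi$ at $z=\bt g$. By Lemma~\ref{lem:etale}, two \'etale maps through the same point differ by a unique germ of diffeomorphism. So tangent spaces, differentials, vector fields and brackets are defined on $G_x$ just as on a manifold, and obey the same rules. A local subduction from a manifold to $G_x$ has surjective differentials.

Put $A_x:=T_{1_x}G_x$. A curve $g(t)$ in a source fiber has the logarithmic derivative
\[ Dg(t):=dR_{g(t)^{-1}}\,\dot g(t)\in A_{\bt g(t)}. \]

\begin{defi}
$\Lie(G)$ is the sheaf of maps $y\mapsto e(y)\in A_y$ which are locally of the form $\de_t|_{t=0}\,g(y,t)$, for a plot $g$ with $\bs g(y,t)=y$ and $g(y,0)=1_y$.
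\end{defi}

A chart $\chi$ at $x$ gives sections $e_i(y):=d\chi_y(\de/\de\lambda^i|_{\lambda=0})$. Their values at $x$ form a basis of $A_x$.

\begin{lem}\label{lem:frame}
After shrinking $U$, there are smooth vector fields $\til e_i$ on $U$ which form a frame along each $U_y$ and satisfy
\[ d\chi_y(\til e_i(u))=dR_{\chi(u)}\,e_i(\bt\chi(u)),\qquad u\in U_y. \]
\end{lem}
\begin{proof}
Put $u_0:=(0,x)$. Lift the plot $(\mu,u)\mapsto\chi(\mu,\bt\chi(u))\,\chi(u)$ to a map $\ell$ into $U$ with $\ell(0,u_0)=u_0$. The map $f:=\ell(0,\cdot)$ satisfies $\chi f=\chi$, so it preserves the projection to $M$. As $\chi_x$ is \'etale, $f$ is the identity on $U_x$ near $u_0$. Hence $f$ is a local diffeomorphism at $u_0$. Replacing $\ell$ by $f^{-1}\ell$, we may assume $f=\Id$. Then $\til e_i:=\de\ell/\de\mu^i(0,\cdot)$ satisfies the equation. At $u_0$ the equation forces $\til e_i=\de/\de\lambda^i$, so these fields are a frame nearby.
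\end{proof}

Let $g(v,t)$ be a plot whose source does not depend on $t$, and suppose that $(0,\bt g(v_0,t_0))\in U$. The plot $g(v,t)g(v,t_0)^{-1}$ has the same target and logarithmic derivative as $g$, and passes through a unit. Lift it to $U$ and expand its velocity in the frame $\til e_i$. We obtain smooth functions $a^i$ near $(v_0,t_0)$ with
\begin{equation}\label{eqn:logder}
D_tg=a^i(v,t)\,e_i(\bt g(v,t)).
\end{equation}

\begin{prop}\label{prop:lie}
$\Lie(G)$ is a tame Lie--Rinehart structure with fibers $A_x$. If $V$ is a connected manifold and $g\colon V\to G_x$ is smooth, then $Dg\colon TV\to A_L$ is a Lie algebroid morphism, where $L$ is a leaf.
\end{prop}
\begin{proof}
By~\eqref{eqn:logder}, every section near $x$ is a smooth combination of the $e_i$. Conversely, $f^ie_i$ is the section defined by the plot $\chi(tf(y),y)$. So $\Lie(G)$ is a locally finitely generated module. Its fiber at $x$ is spanned by $n$ elements and maps onto $A_x\cong\RR^n$, so it equals $A_x$. This gives (T1) and (T2).

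A section $e=f^ie_i$ defines right invariant vector fields $\vec e(g):=dR_g\,e(\bt g)$ on the source fibers. The field $\til e:=(f^i\circ\bt\chi)\,\til e_i$ on $U_y$ is $\chi_y$-related to $\vec e$. Taking $y=x$ and translating shows that $\vec e$ is smooth. Define
\[ [e,e'](y):=[\vec e,\vec e\,'](1_y),\qquad\rho(e):=d\bt(e). \]
We have $[e,e'](y)=d\chi_y\,[\til e,\til e\,'](0,y)$, which is a smooth combination of the $e_i(y)$. So the bracket is again a section. The field $[\vec e,\vec e\,']$ is right invariant, and $\vec e$ is $\bt$-related to $\rho(e)$. The Lie--Rinehart axioms therefore follow from those for vector fields.

An integral curve of $\rho(e)$ through $x$ lifts for a short time to an integral curve of $\til e$ in $U_x$. For $u\in U_x$ we have $A_{\bt\chi(u)}\cong T_{\chi(u)}G_x\cong\RR^n$. So the dimension of the fiber is locally constant along such curves, which gives (T3).

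On $U_x$ the differential of $\chi_x$ is invertible, so $[\til e_i,\til e_j]=(c_{ij}^k\circ\bt\chi)\,\til e_k$ there. This says that $D\chi_x$, which sends $\til e_i$ to $e_i$, is a Lie algebroid morphism. Up to right translation, any $g$ factors locally through such a map $\chi_x$. The last statement follows.
\end{proof}

A smooth groupoid morphism $\Phi\colon G\to G'$ between charted groupoids has a derivative $F\colon A\to A'$ with $F(Dg)=D(\Phi g)$. It is compatible with the anchors. It is smooth by~\eqref{eqn:logder}, applied to plots $\Phi\chi(ta(v),\gamma(v))$. Both $D\chi_x$ and $F\circ D\chi_x=D(\Phi\chi_x)$ are Lie algebroid morphisms. The first is bijective on fibers and covers a submersion to $L$, so it is injective on forms near $x$. Hence $F^*$ commutes with the differentials, and $\Lie(\Phi):=F$ is a morphism. Thus $\Lie$ is a functor. On Lie groupoids it is the usual one.

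\subsection{Development}
Put $\CA:=\Lie(G)$.

\begin{lem}\label{lem:develop}
For every $A$-path $a$ there is a unique curve $g$ in $G_{\gamma(0)}$ with $g(0)=1_{\gamma(0)}$ and $Dg=a$. It depends smoothly on parameters.
\end{lem}
\begin{proof}
Let $g_1,g_2$ be two such curves. Fix $t_0$, take a chart at $z=\gamma(t_0)$, and write $a=a^i(t)e_i(\gamma)$. The curves $g_j(t)g_j(t_0)^{-1}$ lift to $U_z$ through $0$. Both lifts are integral curves of $a^i(t)\til e_i$, so they agree near $t_0$. Hence $g_1^{-1}g_2$ is locally constant, and $g_1=g_2$.

Now let $a(v,t)$ be a smooth family. For $(v,t',t)$ near $(v_0,t_0,t_0)$, follow $a^i(v,t)\til e_i$ from $(0,\gamma(v,t'))$ at time $t'$, in a chart at $\gamma(v_0,t_0)$, and apply $\chi$. This gives a plot $k(v,t',t)$ with $k(v,t',t')$ a unit. Its target solves the same equation as $\gamma$, so $D_tk=a$. Choose a subdivision $0=t_0<\dots<t_m=1$ so fine that, for $v$ near $v_0$, such a plot $k(v,t_j,t)$ is defined on a neighborhood of each $[t_j,t_{j+1}]$. Put $g(v,t):=k(v,t_j,t)\,g(v,t_j)$ there. By uniqueness these definitions agree on overlaps.
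\end{proof}

We call $g$ the \emph{development} of $a$. Connectedness and simple connectedness of source fibers refer to smooth paths and smooth homotopies.

\begin{prop}\label{prop:dev}
The formula $\dev[a]:=g(1)$ defines a smooth groupoid morphism $\dev\colon\Pi_1(\CA)\to G$, which is a local subduction. It is onto if and only if $G$ is source connected. It is an isomorphism if and only if $G$ is source simply connected.
\end{prop}
\begin{proof}
By~\eqref{eqn:logder} and Lemma~\ref{lem:develop}, $g\mapsto Dg$ is a bijection between curves in $G_x$ starting at $1_x$ and $A$-paths starting at $x$. If $g(t,s)$ is a homotopy with fixed endpoints, then $(D_tg,D_sg)$ is a homotopy of $A$-paths, by Proposition~\ref{prop:lie}. Conversely, let $(a,b)$ be a homotopy and let $g(\cdot,s)$ be the development of $a(\cdot,s)$. Then $D_sg$ is the complement of $a$, so $D_sg=b$, and $g(1,s)$ is constant. Thus $\Pi_1(\CA)_x$ is the set of homotopy classes of curves in $G_x$ starting at $1_x$, and $\dev$ takes the endpoint. It is smooth and multiplicative by Lemma~\ref{lem:develop}. It is onto exactly when all $G_x$ are connected, and bijective exactly when they are all simply connected.

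Let $\chi$ be a chart at $x$, and form $\exp$ with the associated sections $e_i$. Lift $\dev\circ\exp$ to a map $f$ into the domain of $\chi$ fixing $(0,x)$. This map preserves the projection to $M$. The curve $t\mapsto\dev\exp(t\lambda,x)$ is the development of $a_{\lambda,x}$, so its initial velocity is $\lambda^ie_i(x)$. Hence the derivative of $f$ along the fiber at $(0,x)$ is the identity, and $f$ is a local diffeomorphism there. So every plot of $G$ through $1_x$ lifts along $\dev$ through $1_x$.

For a plot $p$ through $\dev(h)$, take a local bisection $\sigma$ through $h$. Lift $p\cdot\dev(\sigma(\bs p))^{-1}$ through the unit, and multiply the lift by $\sigma(\bs p)$. This shows that $\dev$ is a local subduction. Finally, a bijective local subduction is a diffeomorphism.
\end{proof}

\section{Lie's theorems}
\subsection{The correspondence}
\begin{thm}\label{thm:main}\leavevmode
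\begin{enumerate}[(a)]
\item A Lie--Rinehart structure $\CA$ is isomorphic to $\Lie(G)$ for some charted groupoid $G$ if and only if it is tame. In that case $\Pi_1(\CA)$ is charted and source simply connected, and $\Lie(\Pi_1(\CA))\cong\CA$ canonically.
\item Let $G,G'$ be charted, with $G$ source simply connected. Every morphism $\Lie(G)\to\Lie(G')$ is the derivative of a unique smooth groupoid morphism $G\to G'$.
\item If $G$ is charted and source connected, then $\dev\colon\Pi_1(\Lie(G))\to G$ is a surjective local subduction whose derivative is the identity.
\end{enumerate}
In particular, $\Lie$ and $\Pi_1$ are inverse equivalences between the category of source simply connected charted groupoids and the category of tame Lie--Rinehart structures.
\end{thm}

What remains is to differentiate $\Pi_1(\CA)$.

\begin{lem}\label{lem:recover}
Let $\CA$ be tame. There is a unique isomorphism $\iota\colon\CA\to\Lie(\Pi_1(\CA))$ such that, for every $A$-path $a$, the curve $g_a(t):=[a]_0^t$ satisfies $Dg_a=\iota\circ a$.
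\end{lem}
\begin{proof}
Choose sections $e_i$ whose values form a basis of $A_x$. Then $\exp$ is a chart at $x$. Let $e_i'$ be the associated generators of $\Lie(\Pi_1(\CA))$, and define a linear isomorphism $\iota_x$ by $e_i(x)\mapsto e'_i(x)$. If $a$ starts at $x$, then~\eqref{eqn:lift} and $\theta(0,x)=\Id$ give $\dot g_a(0)=\iota_x\,a(0)$. This characterizes $\iota_x$, which is therefore independent of the $e_i$. By right translation, $Dg_a=\iota\circ a$ at all times.

For $a=a_{\lambda,y}$ we have $g_a(t)=\exp(t\lambda,y)$. Hence $\iota_y\,e_i(y)=e'_i(y)$ for all $y$ near $x$. Both sheaves satisfy (T2), so $\iota$ is an isomorphism of modules. It preserves anchors because $\bt g_a$ is the base path of $a$.

Let $\bar c_{ij}^k$ be structure functions for the bracket of $\Lie(\Pi_1(\CA))$, transported to $\CA$. Fix small $\lambda,\mu\in\RR^n$, put $a(t,s):=a_{\lambda+s\mu,x}(t)$, and let $b$ be the complement. The map $g(t,s):=[a(\cdot,s)]_0^t$ satisfies $D_tg=\iota a$. By~\eqref{eqn:slide} it also satisfies $D_sg=\iota b$. By Proposition~\ref{prop:lie}, the pair $(a,b)$ is thus a square for both brackets. The $e_k$ are a frame along the leaf near $x$, so subtracting the two versions of~\eqref{eqn:square} gives
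\[ (c_{ij}^k-\bar c_{ij}^k)(\gamma)\,a^ib^j=0. \]
At $s=0$ we have $a^i=\lambda^i$ and, by~\eqref{eqn:complement}, $b^j=t\mu^j+O(t^2)$. Dividing by $t$ and letting $t\to0$ gives $c^k_{ij}(x)=\bar c^k_{ij}(x)$. By the Leibniz rule the two brackets of any two sections have the same value at $x$. As $x$ was arbitrary, the brackets agree by (T2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(a) Tameness is necessary by Proposition~\ref{prop:lie}. It is sufficient by Theorem~\ref{thm:charts} and Lemma~\ref{lem:recover}. The lemma also says that the development of $\iota a$ in $\Pi_1(\CA)$ is $g_a$. So $\dev$ is the identity of $\Pi_1(\CA)$ under $\iota$, and $\Pi_1(\CA)$ is source simply connected by Proposition~\ref{prop:dev}.

(b) A morphism $F$ takes smooth families of paths to smooth families of paths, and homotopies to homotopies. So it induces a smooth groupoid morphism $\Pi_1(F)$. Put $\Phi:=\dev\circ\Pi_1(F)\circ\dev^{-1}$. It takes the development of $a$ to the development of $Fa$, so its derivative is $F$. By Lemma~\ref{lem:develop}, any morphism with derivative $F$ acts in this way on developments. It is therefore unique, since $G$ is source connected.

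(c) The curve $\dev\circ g_a$ is the development of $a$, so $\Lie(\dev)\circ\iota=\Id$. The rest is Proposition~\ref{prop:dev}.

By (a) and (b), $\Lie$ is essentially surjective and fully faithful on source simply connected groupoids, with inverse $\Pi_1$.
\end{proof}

\section{Comparison to the holonomy groupoid}\label{sec:hol}
\subsection{Other integrations}
An \emph{integration} of a tame structure $\CA$ is a source connected charted groupoid $G$ with an isomorphism $\Lie(G)\cong\CA$ over the identity of $M$.

\begin{defi}[Admissible]
A normal subgroupoid $N\subseteq\Pi_1(\CA)$ which contains the units and consists of isotropy arrows is \emph{admissible} if each $N_x$ is totally disconnected and each element of $N$ lies on a smooth local section of $\bs$ with values in $N$.
\end{defi}

\begin{prop}\label{prop:classify}
Up to isomorphism, the integrations of $\CA$ are exactly the quotients $\Pi_1(\CA)/N$ with $N$ admissible. For each of them the quotient map is a local subduction.
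\end{prop}
\begin{proof}
Let $G$ be an integration and put $N:=\ker(\dev)$. By Theorem~\ref{thm:main}(c), $G\cong\Pi_1(\CA)/N$. Lifting the unit map of $G$ gives the local sections. A curve $h$ in $N_x$ has $Dh=D(\dev h)=0$, so it is constant.

Conversely, let $N$ be admissible and let $\pi$ be the quotient map. A plot of the quotient has some local lift. Multiplying by a local section of $N$, we can make the lift pass through any given preimage. So $\pi$ is a local subduction. Let $\exp$ be a chart at $x$, and let $u$ be a curve in $(\pi\exp)^{-1}(1_x)$. Then $\exp u$ lies in $N_x$, so it is constant. As $\exp_x$ is \'etale, $u$ is constant. Thus $\pi\exp$ is also a chart at $x$. Comparing the two charts, $\Lie(\pi)$ is bijective on fibers and takes generators to generators. So it is an isomorphism.
\end{proof}

Combining this with Theorem~\ref{thm:charts}(c), every integration of $\CA$ is both a quotient of the space of paths and a quotient of $\CW$, with the same diffeology.

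\subsection{The smallest integration of a foliation}
Let $\CF$ be a singular foliation. Form $\CW$ using sections whose values are a basis of the fiber at the center. Its components are then the compositions of path holonomy bisubmersions, which may be taken as small as we like~\cite{AS}. A point of $\CW$ \emph{carries} the germ of $\bt\sigma$ for each local bisection $\sigma$ of $\CW$ through it. The groupoid $\CH(\CF)^{AS}$ is the quotient of $\CW$ which identifies two points when they carry a common germ. The groupoid $\CH(\CF)^{GV}$ is the quotient of the space of paths which identifies two paths when they have the same holonomy transformation.

Let $\Nh\subseteq\Pi_1(\CF)$ be the set of arrows which lie on a local bisection $\sigma$ with $\bt\sigma=\Id$.

\begin{thm}\label{thm:hol}
The set $\Nh$ is the largest admissible subgroupoid of $\Pi_1(\CF)$. Hence $\CH(\CF):=\Pi_1(\CF)/\Nh$ is an integration of $\CF$, and every integration has a unique morphism onto it whose derivative is the identity. As diffeological groupoids,
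\[ \CH(\CF)^{AS}\cong\CH(\CF)\cong\CH(\CF)^{GV}. \]
\end{thm}
\begin{proof}
Since every arrow lies on a local bisection, $\Nh$ is normal. By definition it is a union of local sections, and it contains every admissible subgroupoid. To see that $\Nh_x$ is totally disconnected, we use a period bound, as Debord does in~\cite{Deb}.

Let $X_i\in\CF$ give a basis of the fiber at $x$. Shrink $U$ so that each $\gamma_{\lambda,y}$ stays in a coordinate ball on which $\lambda^iX_i$ is $\frac12$-Lipschitz. If such a curve $\gamma$ is closed, then
\[ |\dot\gamma(t)|=\Bigl|\int_0^1\bigl(\dot\gamma(t)-\dot\gamma(s)\bigr)\,ds\Bigr|\le\tfrac12\max|\dot\gamma|, \]
so it is constant. Suppose $\exp(\lambda_0,x)\in\Nh$. Lift the corresponding bisection to $y\mapsto(\lambda(y),y)$ with $\lambda(x)=\lambda_0$. All the curves $\gamma_{\lambda(y),y}$ are closed, so the vector field $\lambda^i(y)X_i(y)$ vanishes near $x$. Its value in the fiber at $x$ is then zero, so $\lambda_0=0$. Since $\exp$ is a local subduction, a curve in $\Nh_x$ through $1_x$ is constant near that time. By translation, every curve in $\Nh_x$ is constant. Proposition~\ref{prop:classify} now gives the second assertion, uniqueness being proved as in Theorem~\ref{thm:main}(b).

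The map $\pi\colon\CW\to\CH(\CF)$ is a surjective local subduction. If $\pi(w)=\pi(w')$, take a bisection $\sigma$ through $w$ and lift $\pi\sigma$ through $w'$. The lift is a bisection which carries the same germ. Conversely, if bisections through $w$ and $w'$ carry the same germ, then their images in $\Pi_1(\CF)$ differ by a section of $\Nh$, so $\pi(w)=\pi(w')$. Hence $\CH(\CF)^{AS}\cong\CH(\CF)$.

Homotopic paths have the same holonomy transformation~\cite[Theorem 3.2.1]{GV}, so $\CH(\CF)^{GV}$ is a diffeological quotient of $\Pi_1(\CF)$. Every arrow of $\Pi_1(\CF)$ comes from a word. Two words have the same holonomy transformation if and only if they carry a common germ, by the theorem of Androulidakis and Zambon~\cite{AZ2}; see~\cite[Theorem 5.1.1]{GV}. So this quotient is $\CH(\CF)$.
\end{proof}

\section{Comparison to Lie algebroids}\label{sec:counter}
\subsection{A foliation which comes from no Lie algebroid}
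We say that a foliation \emph{comes from a Lie algebroid} on an open set $O$ if its restriction to $O$ is the image of the sheaf of sections of a finite rank Lie algebroid over $O$ under the anchor.

\begin{thm}\label{thm:counter}
There is a singular foliation $\CF$ of $\RR^3$, generated by three vector fields, which does not come from a Lie algebroid on any neighborhood of the origin.
\end{thm}

\begin{rem}
Three generators are needed. If $[X_1,X_2]=c^1X_1+c^2X_2$, the same formula defines a Lie algebroid of rank two, because the Jacobiator is an alternating tensor in three arguments.
\end{rem}

We first construct a foliation $\CF_0$ with an obstruction along a closed disc, and then let copies of it accumulate at a point.

Use coordinates $(p,z)\in\RR^2\times\RR$, and let $\vartheta$ be the polar angle of $p$. Put
\[ y:=|p|^2-1,\qquad w:=yz,\qquad Q:=\{y>0,\ z>0\},\qquad \Delta:=\{y<0\}\subseteq\RR^2. \]
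Away from $y=0$, the functions $(p,w)$ are coordinates. On $Q$ we may also use $(p,\tau)$, where $\tau:=e^{1/w}$. Define vector fields on $Q$ by
\[ T:=w\,e^{-1/w}\,z\de_z=-\de_\tau,\qquad Z:=e^{-\tau}\,T. \]
Their coefficients are flat along $w=0$, so they extend by zero to smooth vector fields on $\RR^3$. Note that $Z$ has no zeros in $Q$.

The vector fields on $\RR^2$ tangent to the unit circle form a locally free module of rank two. They are the sections of a Lie algebroid $B$, which is trivial as a bundle. Let $Y_1,Y_2$ be a frame. Choose a smooth $1$-form $\alpha$ on $\RR^2$ which equals $d\vartheta$ on $\{y>-\frac12\}$. For $Y\in\Gamma(B)$, put
\[ \widehat Y:=Y-\frac{Y(y)}{y}\,z\de_z+\alpha(Y)\,T. \]
This is a smooth vector field on $\RR^3$. Outside $\overline Q\cup\{y=0\}$ it equals $Y$ in the coordinates $(p,w)$. On $Q$ it equals $Y-d\vartheta(Y)\,\de_\tau$ in the coordinates $(p,\tau)$. Since $d\vartheta$ is closed, the identities
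\begin{equation}\label{eqn:brackets}
[\widehat Y,\widehat{Y'}]=\widehat{[Y,Y']},\qquad[\widehat Y,Z]=\alpha(Y)\,Z
\end{equation}
hold on these two open sets. By density they hold everywhere. So $\widehat Y_1,\widehat Y_2,Z$ generate a singular foliation $\CF_0$.

By~\eqref{eqn:brackets}, transport around the unit circle rescales the generator $Z$. We will see that a Lie algebroid would have to continue this monodromy into the disc, where it must be trivial.

\begin{prop}\label{prop:obstruction}
The foliation $\CF_0$ does not come from a Lie algebroid on any open set $O$ containing $\overline\Delta\times\{0\}$.
\end{prop}
\begin{proof}
Suppose that it comes from $E\to O$.

\emph{Step 1: restriction to the plane.} For a local section $e$ of $E$, write
\[ \rho(e)=f^1\widehat Y_1+f^2\widehat Y_2+gZ. \]
The $f^i$ are uniquely determined, as one sees by projecting to $\RR^2$. So $g$ is uniquely determined on $\overline Q$. All of $\CF_0$ is tangent to $P:=O\cap\{z=0\}$, and $Z$ vanishes there. Hence $E|_P$ is a Lie algebroid. The formulas
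\[ \pi(e):=f^iY_i,\qquad\xi(e):=g \]
define a Lie algebroid morphism $\pi\colon E|_P\to B|_P$, and a smooth linear form $\xi$ on $E$ over $P_+:=P\cap\{y\ge0\}\subseteq\overline Q$.

Since the $\widehat Y_i$ are in the image of $\rho$, the map $\pi$ is onto. So $K:=\ker\pi$ is a vector bundle with a fiberwise bracket $\beta\colon\wedge^2K\to K$. Since $Z$ is in the image of $\rho$, the form $\xi|_K$ is nowhere zero. Let $e$ be a section of $E|_P$ and $k$ a section of $K$. Extend them off $P$, and use~\eqref{eqn:brackets} to compute the coefficient of $Z$ in $[\rho(e),\rho(k)]$. On $P_+$ we get
\begin{equation}\label{eqn:xi}
\xi([e,k])=\pi(e)\bigl(\xi(k)\bigr)+d\vartheta(\pi(e))\,\xi(k).
\end{equation}
In particular $\xi\circ\beta=0$ on $P_+$.

\emph{Step 2: monodromy.} Choose a splitting $\sigma$ of $\pi$, and put $\nabla_Yk:=[\sigma Y,k]$. By the Jacobi identity, $\nabla\beta=0$, and the curvature of $\nabla$ takes values in $\im\beta$. Over $\Delta$ we have $B=T\Delta$, so $\nabla$ is an ordinary connection there. Thus $\beta$ has constant rank $r$ over $\Delta$, and $\nabla$ induces a flat connection on $K/\im\beta$.

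Parameterize the ray $\vartheta=0$ near the unit circle by $y\in(-\epsilon,\epsilon)$, and trivialize $K$ along it. Let $h(y)$ be parallel transport once around the circle through the point $y$. This is smooth in $y$, because $\de_\vartheta$ is a section of $B$. Since $\Delta$ is simply connected,
\begin{equation}\label{eqn:inside}
\im(h(y)-\Id)\subseteq\im\beta(y)\qquad\text{for }y<0.
\end{equation}
On the other hand, \eqref{eqn:xi} shows that a parallel section $k$ along the unit circle satisfies $\de_\vartheta\,\xi(k)=-\xi(k)$. Hence
\begin{equation}\label{eqn:outside}
\xi\circ h(0)=e^{-2\pi}\,\xi .
\end{equation}

\emph{Step 3: crossing the circle.} Along the ray, consider
\[ \Lambda:=\wedge^r\beta\colon\wedge^r(\wedge^2K)\to\wedge^rK, \]
with $\Lambda=1$ if $r=0$. It is nonzero for $y<0$. It is parallel along $y\de_y$, which is a section of $B$ near the circle. So $y\,\Lambda'(y)=C(y)\Lambda(y)$ for a smooth matrix function $C$. Therefore $|\frac{d}{dy}\log|\Lambda||\le m/|y|$ for small $y<0$ and some constant $m$. Integrating gives $|\Lambda(y)|\ge c\,|y|^m$ there, with $c>0$. Thus $\Lambda$ is not flat at $0$, and
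\[ \Lambda(y)=y^j\Lambda_0(y) \]
for some integer $j\ge0$ and some smooth $\Lambda_0$ with $\Lambda_0(0)\ne0$.

Choose a constant vector $\omega$ such that $\Omega(y):=\Lambda_0(y)\,\omega$ is nonzero at $0$. For $y\ne0$ we have $\Omega(y)\in\wedge^r\im\beta(y)$. Choose a constant vector $k$ with $\xi(k)\neq0$ at $y=0$, and put $v(y):=h(y)k-k$.

For $y<0$, the space $\im\beta(y)$ has dimension $r$, so~\eqref{eqn:inside} gives $v\wedge\Omega=0$. For $y>0$, the form $\xi$ vanishes on $\im\beta(y)$, so the contraction $\iota_\xi\Omega$ is zero. By continuity both identities hold at $y=0$. There, by~\eqref{eqn:outside},
\[ 0=\iota_\xi(v\wedge\Omega)=\xi(v)\,\Omega=(e^{-2\pi}-1)\,\xi(k)\,\Omega\neq0. \]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Choose disjoint open balls $O_m\subseteq\RR^3$ which shrink to the origin, and let $O$ be their union. Identify each ball with $\RR^3$ by a diffeomorphism and transplant the generators of $\CF_0$. We get vector fields $X_1,X_2,X_3$ on $O$ with $[X_i,X_j]=c_{ij}^kX_k$, for smooth functions $c_{ij}^k$ on $O$.

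Let $(\eta_l)_{l\ge1}$ be a partition of unity on $O$ with compact supports. Choose $\epsilon_l>0$ so small that
\[ \epsilon_l\eta_lX_i,\qquad\epsilon_l\eta_lc_{ij}^k,\qquad\epsilon_lX_i(\eta_l) \]
all have $C^l$-norm at most $2^{-l}$ on $\RR^3$. Put $\psi:=\sum_l\epsilon_l\eta_l$, which is positive on $O$. Then $\psi X_i$, $\psi c_{ij}^k$ and $X_i(\psi)$ extend smoothly by zero to $\RR^3$, and
\[ [\psi X_i,\psi X_j]=(\psi c_{ij}^k)\,\psi X_k+X_i(\psi)\,\psi X_j-X_j(\psi)\,\psi X_i \]
holds everywhere. So the three fields $\psi X_i$ generate a singular foliation $\CF$. Its restriction to each $O_m$ is a copy of $\CF_0$. Every neighborhood of the origin contains some $O_m$, so Proposition~\ref{prop:obstruction} applies.
\end{proof}

\subsection{Consequence for charts}
We conclude that the charts of Theorem~\ref{thm:charts} cannot in general be replaced by Lie groupoids, even of larger dimension and even after passing to the holonomy groupoid.

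\begin{cor}
Let $\CF$ be the foliation of Theorem~\ref{thm:counter}, and let $G$ be any integration of it, for instance $\Pi_1(\CF)$ or $\CH(\CF)$. No Lie groupoid over a neighborhood $O$ of the origin has a morphism to $G$ which covers the inclusion of $O$ and is a local subduction.
\end{cor}
\begin{proof}
Such a morphism would restrict to local subductions of source fibers, so its derivative would be onto each fiber of $\CF|_O$. By Nakayama's lemma, $\CF$ would come from a Lie algebroid on $O$.
\end{proof}

\end{document}
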